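\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\scalar}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\title{Affine Quermassintegral Inequalities\\ without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
E.~Milman and Yehudayoff proved that ellipsoids minimize the $k$-th affine quermassintegral among convex bodies of given volume in $\R^n$. Gardner asked whether convexity can be dropped. We show that it can when $k=n-1$, and for every $n>k$ once $k$ exceeds a universal constant: the sharp inequality holds for all bounded Borel sets, with equality only for ellipsoids up to null sets. In particular, Petty's projection inequality holds for arbitrary sets, with shadows counted without multiplicity. For the finitely many remaining values of $k$ we obtain the inequality up to a factor $\max(0.9,1-C/n)$. The proofs replace Steiner symmetrization by a one-sided erosion and an entropy inequality on the Grassmannian.
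\end{abstract}

\section{Introduction}

Let $K$ be a convex body in $\R^n$ and let $1\le k\le n-1$. The size of its $k$-dimensional shadows is measured by
\begin{equation}\label{eq:Q}
\Q_{k,p}(K):=\frac{\omega_n}{\omega_k}\Big(\int_{G_{n,k}}|P_FK|^p\,d\sigma(F)\Big)^{1/p}.
\end{equation}
Here $\omega_j$ is the volume of the unit ball of $\R^j$, $\sigma$ is the invariant probability measure on the Grassmannian, and $P_F$ is orthogonal projection. The case $p=1$ gives the classical quermassintegrals, and $p=-1$ the harmonic ones \cite{Had,Lut88}. The case $p=-n$ gives Lutwak's \emph{affine quermassintegrals} $\Phi_k:=\Q_{k,-n}$ \cite{Lut84}, which Grinberg \cite{Gri} showed to be invariant under volume-preserving affine maps. Write $B_K$ for a ball with the volume of $K$. The following was conjectured in \cite{Lut88} and proved in \cite{MY}.

\begin{thm}[E.~Milman--Yehudayoff]\label{thm:MY}
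Every convex body $K\subset\R^n$ satisfies
\begin{equation}\label{eq:main}
\Phi_k(K)\ge\Phi_k(B_K),
\end{equation}
and equality holds exactly for ellipsoids.
\end{thm}

For $k=n-1$ this is Petty's projection inequality \cite{Petty}. By Jensen's inequality, (\ref{eq:main}) implies the corresponding bound on $\Q_{k,p}$ for all $p\ge-n$.

\subsection{General sets}

Convexity is not needed to state (\ref{eq:main}), and Gardner \cite[Problem 9.4]{Gar} asked whether it holds for all compact sets. The case $k=1$ was settled in \cite[Section 8.1]{MY}. All cases $k\ge2$, including Petty's, were left open there, and the much weaker inequality for $p=0$ was announced. Recently Karasev, Petrunin and Plakhov \cite{KPP} proved the isoperimetric inequality for the mean shadows of compact sets, which is the case $p=1$. Petty's inequality has been extended to smooth domains by Zhang \cite{Zhang}, and to sets of finite perimeter by Wang \cite{Wang} and Lin \cite{Lin}. Those extensions count each point of the shadow with multiplicity, and so give no lower bound on the shadow itself. We know of no earlier sharp bound for general compact sets with $k\ge2$ and $p<0$.

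We use a notion of shadow which ignores null sets. The \emph{essential projection} of a bounded Borel set $K$ onto $F\in G_{n,k}$ is
\[
K_F:=\{y\in F\;;\;\mathcal L^{n-k}(K\cap(y+F^\perp))>0\}.
\]
From now on $\Q_{k,p}$ and $\Phi_k$ are defined with $|K_F|$ in place of $|P_FK|$. Nothing changes for convex bodies. Since $K_F\subset P_FK$, all the inequalities below also hold for ordinary projections of compact sets. Our main result is:

\begin{thm}\label{thm:main}
There is a universal integer $k_0\ge2$ with the following property. If $k=n-1$ or $k_0\le k\le n-1$, then (\ref{eq:main}) holds for every bounded Borel set $K\subset\R^n$ of positive volume. Equality holds if and only if $K$ is an ellipsoid up to a null set.
\end{thm}

Together with the case $k=1$ of \cite{MY}, this answers Gardner's question completely in $\R^3$. We do not compute $k_0$, and we do not obtain the exact inequality when $2\le k<\min(k_0,n-1)$.

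\subsection{Two complements}

In that remaining range one can give up a little in the constant, or keep the sharp constant for an exponent of the optimal order.

\begin{thm}\label{thm:all}
For all $1\le k\le n-1$ and all bounded Borel sets $K\subset\R^n$ of positive volume:
\begin{enumerate}
\item[(i)] $\Phi_k(K)\ge\exp\big(-\frac1{10}\min(1,\frac{k_0}n)\big)\Phi_k(B_K)\ge0.9\,\Phi_k(B_K)$.
\item[(ii)] $\Q_{k,p}(K)\ge\Q_{k,p}(B_K)$ whenever $p\ge-\max(k+1,n/k_0)$.
\end{enumerate}
\end{thm}

The factor in (i) multiplies $\Phi_k$ itself, not its $k$-th root.

Both theorems start from a form of Minkowski's first inequality. Put $b_K(v):=|v|\,|K_{v^\perp}|$ and $b_K(0):=0$. For a finite, compactly supported measure $\nu$ on $\R^n$, let $Z_\nu$ be the zonoid with support function $\frac12\int|\scalar{v,\cdot}|\,d\nu(v)$.

\begin{thm}\label{thm:W}
For every bounded Borel set $K\subset\R^n$ of positive volume,
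\begin{equation}\label{eq:W}
\int b_K\,d\nu\ge n|K|^{\frac{n-1}n}|Z_\nu|^{\frac1n}.
\end{equation}
\end{thm}

Measures on the coordinate axes give the Loomis--Whitney inequality, and the rotation-invariant case gives the mean shadow inequality for hyperplanes. For convex $K$, (\ref{eq:W}) is classical, and Ball \cite{Ball} used it to generalize the Loomis--Whitney inequality.

\subsection{The difficulty}

The proof of Theorem \ref{thm:MY} rests on a convexity property of $F\mapsto|P_FK|$ which fails for general sets. Instead of symmetrizing, we remove the last $\eps$ of the measure of $K$ from every line parallel to a unit vector $v$. This costs at most $\eps|K_{v^\perp}|$ in volume, however many pieces the lines meet, and it shrinks all the projections at a controlled rate. The operation is a substitute for the inner parallel bodies used by Bol and Hadwiger (see \cite{Had}).

For an extremal counterexample, erosion bounds $|K_{v^\perp}|$ from below, while induction on $n$ bounds it from above. The two bounds are different averages over the Grassmannian, and the main task is to compare them. The Brascamp--Lieb inequality does so up to a factor $e^{1/10}$. To remove this factor we choose a position in which the spherical harmonics of degree two vanish. The higher harmonics then have small multipliers, and in high dimension this is enough.

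\subsection*{Organization}

Section \ref{sec:pre} collects notation and known facts. Section \ref{sec:ero} proves Theorem \ref{thm:W} and the case $k=n-1$ of (\ref{eq:main}). Section \ref{sec:iso} derives the remaining inequalities from an entropy inequality, which is proved in Section \ref{sec:ent}. Equality is analyzed in Section \ref{sec:eq}, and Section \ref{sec:end} records what is left open.

\section{Notation and preliminaries}\label{sec:pre}

Sets are bounded and Borel, and are identified when they differ by a null set. The letter $\sigma$ denotes the invariant probability measure on whichever sphere or Grassmannian is in use, and $\S(F)$ is the unit sphere of $F$. A function is \emph{pinched} if it is Borel and lies between two positive constants.

By Fubini's theorem, $K_F$ is the smallest set with $K\subset P_F^{-1}(K_F)$ up to null sets, and $(K_F)_E=K_E$ for $E\subset F$. If $|K|>0$, then $F\mapsto|K_F|$ is pinched, and $|K_{\{0\}}|=1$.

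For a probability measure $\mu$ with density $g$ relative to $\sigma$, write $D(\mu)=D(g):=\int g\log g\,d\sigma\ge0$. We will often use Gibbs' inequality
\begin{equation}\label{eq:Gibbs}
\int\varphi\,d\mu\le D(\mu)+\log\int e^\varphi d\sigma .
\end{equation}

\subsection{Constants}

Let $\chi_j$ be the length of a standard Gaussian vector in $\R^j$, and let $r_j:=\mathbb E\chi_j=j\omega_j/(\sqrt{2\pi}\,\omega_{j-1})$. Throughout,
\begin{equation}\label{eq:c}
\alpha:=\frac kn,\qquad c:=\int_{\S^{n-1}}|P_Fv|\,d\sigma(v)=\frac{r_k}{r_n}=\frac{k\,\omega_k\,\omega_{n-1}}{n\,\omega_{k-1}\,\omega_n}.
\end{equation}
Set $\eta_j:=\log\big(j!\,\omega_j(r_j/j)^j\big)-\frac j2\log\frac{2\pi}e$. Let $R(x)$ be the remainder in Stirling's formula for $\log\Gamma(x)$, so that $\frac1{12x}-\frac1{360x^3}<R(x)<\frac1{12x}$. The duplication formula gives
\[
\log\frac{r_j}{\sqrt j}=R(j)-2R(j/2),\qquad \eta_j=\tfrac12\log2+(j+1)R(j)-(2j+1)R(j/2).
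\]
With $\eta:=\frac12\log2-\frac14=0.0965\ldots$, and using $1-\alpha\ge\frac1{k+1}$, we obtain
\begin{equation}\label{eq:eta}
0<\eta_j<\eta<\tfrac1{10},\qquad \eta_j=\eta-\frac1{12j}+O(j^{-2}),\qquad 1\le\frac{\sqrt\alpha}c\le1+O\Big(\frac{1-\alpha}k\Big).
\end{equation}

\subsection{Isotropic measures}

A probability measure $\mu$ on $G_{n,k}$ is \emph{isotropic} if $\int P_F\,d\mu=\alpha\,\mathrm{Id}$. For $S\in SL(n)$, let $J_S(F)$ be the Jacobian of $S|_F:F\to SF$. The map $F\mapsto SF$ has Jacobian $J_S(F)^{-n}$ relative to $\sigma$ (see \cite{Gri}). Also,
\begin{equation}\label{eq:lin}
P_{SF}\circ S^{-*}=(S|_F)^{-*}\circ P_F,\qquad\text{so}\qquad |(S^{-*}K)_{SF}|=|K_F|/J_S(F),
\end{equation}
where $S^{-*}$ is the inverse adjoint. Thus $\Phi_k$ is affine-invariant for general sets too. The next lemma is the Grassmannian form of a familiar normalization (cf.\ \cite{Tyler}).

\begin{lemma}\label{lem:pos}
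If $\mu$ has a pinched density, there is $S\in SL(n)$ such that $S_*\mu$ is isotropic and $\int\log J_S\,d\mu\le0$.
\end{lemma}
\begin{proof}
Let $s_1\ge\dots\ge s_n$ be the singular values of $S$, and let $E$ be spanned by the first $k$ right singular vectors. Then $J_S(F)\ge s_1\cdots s_k|\det(P_E|_F)|$. The logarithm of the last factor is $\sigma$-integrable, with integral independent of $E$. Hence $\int\log J_S\,d\mu\to\infty$ as $S\to\infty$ in $SL(n)$. The minimum is therefore attained, and is at most $0$. At a minimizer, $\int\mathrm{tr}(XP_{SF})\,d\mu=0$ for all traceless $X$.
\end{proof}

For isotropic $\mu$ and positive functions $g_F$ on $F$, the geometric Brascamp--Lieb inequality \cite{Barthe} reads
\begin{equation}\label{eq:BL}
\int_{\R^n}\exp\Big(\frac1\alpha\int\log g_F(P_Fx)\,d\mu\Big)dx\le\exp\Big(\frac1\alpha\int\log\Big(\int_Fg_F\Big)d\mu\Big).
\end{equation}
It is usually stated for finitely supported $\mu$, so let us justify the general case. Our $g_F$ are jointly Borel and satisfy $-C(1+|x|^2)\le\log g_F(x)\le C-|x|/C$. Let $w$ be the probability density proportional to the left integrand, let $w_F$ be its marginals, and let $h$ denote differential entropy. For finitely supported isotropic measures one has $\alpha h(w)\le\int h(w_F)\,d\mu$ \cite{CCE}. This extends to all isotropic $\mu$, because the mean of the bounded map $F\mapsto(P_F,h(w_F))$ is a finite convex combination of its values. Integrating $h(w_F)+\int w_F\log g_F\le\log\int g_F$ against $\mu$ now gives (\ref{eq:BL}).

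\section{Erosion and the case $k=n-1$}\label{sec:ero}

\subsection{One-sided erosion}

For $v\in\R^n$ define
\[
E_vK:=\big\{x\in K\;;\;\mathcal L^1\{t\ge0\;;\;x+tv\in K\}\ge1\big\}.
\]

\begin{lemma}\label{lem:ero}
As $\eps\downarrow0$, the quotient $(|K|-|E_{\eps v}K|)/\eps$ increases to $b_K(v)$. Moreover, $(E_vK)_F\subset E_{P_Fv}(K_F)$ for every subspace $F$.
\end{lemma}
\begin{proof}
For $v\ne0$, the volume removed is $\int_{v^\perp}\min\big(\eps|v|,\mathcal L^1(K\cap(y+\R v))\big)dy$. This gives the first claim. By Fubini's theorem, $E_v$ preserves inclusions up to null sets. Hence $E_vK\subset E_vP_F^{-1}(K_F)=P_F^{-1}E_{P_Fv}(K_F)$.
\end{proof}

Let $\V\ge0$ be a set function which is monotone under inclusion. Call a set $A$ of positive volume \emph{reduced for $\V$} if
\[
|A'|-\V(A')\le|A|-\V(A)\qquad\text{for all }A'\subset A.
\]
By Lemma \ref{lem:ero}, a reduced set satisfies
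\begin{equation}\label{eq:first}
b_A(v)\ge\limsup_{\eps\downarrow0}\frac{\V(A)-\V(E_{\eps v}A)}\eps\qquad\text{for all }v.
\end{equation}
Reduced sets exist by the usual argument for ordering principles \cite{BB}.

\begin{lemma}\label{lem:red}
If $|K|>\V(K)$, then $K$ contains a set which is reduced for $\V$.
\end{lemma}
\begin{proof}
Put $J:=|\cdot|-\V$ and $A_1:=K$. Choose $A_{j+1}\subset A_j$ with $J(A_{j+1})\ge J(A_j)$ and $J(A_{j+1})\ge\sup_{A'\subset A_j}J(A')-1/j$. By monotonicity of $\V$, the set $A:=\bigcap A_j$ has $J(A)\ge\lim J(A_j)$. So $J(A)>0$, and $J(A)\ge J(A')$ for all $A'\subset A$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:W}}

The theorem is an identity for $n=1$. For a measure $\nu$ on $\S^{n-1}$ with $|Z_\nu|=1$, put $\V_\nu(A):=(\frac1n\int b_A\,d\nu)^{n/(n-1)}$. Recall that $Z=Z_\nu$ satisfies $\int b_Z\,d\nu=n|Z|$ and $|Z+[0,v]|=|Z|+b_Z(v)$ \cite[Section 5.3]{Sch}.

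\begin{lemma}\label{lem:Wstep}
Assume Theorem \ref{thm:W} in dimension $n-1$. Suppose that $A$ is reduced for $\lambda\V_\nu$, and that $b_A=r\,b_Z$ holds $\nu$-a.e.\ for some $r>0$. Then $\lambda\le1$. If $\lambda=1$, then for $\nu$-a.e.\ $v$ the set $A_{v^\perp}$ and the measure $(P_{v^\perp})_*\nu$ give equality in (\ref{eq:W}).
\end{lemma}
\begin{proof}
We have $\frac1n\int b_A\,d\nu=r$. So (\ref{eq:first}), Lemma \ref{lem:ero} and monotone convergence give
\[
b_A(w)\ge\frac{\lambda r^{\frac1{n-1}}}{n-1}\int b_{A_{v^\perp}}(P_{v^\perp}w)\,d\nu(v).
\]
Integrate against $d\nu(w)$, and apply (\ref{eq:W}) in $v^\perp$, where the zonoid is $P_{v^\perp}Z$. We get
\[
nr\ge\lambda r^{\frac1{n-1}}\int b_A^{\frac{n-2}{n-1}}\,b_Z^{\frac1{n-1}}\,d\nu=\lambda nr.\qedhere
\]
\end{proof}

Fix unit vectors $v_1,\dots,v_N$ spanning $\R^n$. Let $\V:=\inf\V_\nu$, taken over all $\nu=\sum a_i\delta_{v_i}$ with $a_i\ge0$ and $|Z_\nu|=1$. The infimum is attained for sets of positive volume. Suppose that $|K|>\lambda\V(K)$ for some $\lambda>1$. Take $A$ reduced for $\lambda\V$, and $\nu$ optimal for $A$. Then $A$ is also reduced for $\lambda\V_\nu$. Since $\partial|Z_\nu|/\partial a_i=b_Z(v_i)$, Lagrange multipliers give $b_A(v_i)=r\,b_Z(v_i)$ whenever $a_i>0$. This contradicts Lemma \ref{lem:Wstep}.

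By homogeneity, (\ref{eq:W}) follows for all finitely supported $\nu$. The general case follows by sampling from $\nu$ and applying the strong law of large numbers to $b_K$ and to the support function. \qed

\subsection{Petty's inequality for general sets}\label{sub:Petty}

We now follow Petty's argument \cite{Petty}. Let $L:=\{b_K\le1\}$, and let $\nu$ be Lebesgue measure on $L$. Then $\int b_K\,d\nu=\frac n{n+1}|L|$. Busemann's random simplex inequality \cite{Bus} states that
\[
|Z_\nu|=\frac1{n!}\int_{L^n}|\det(x_1,\dots,x_n)|\,dx\ge C_n|L|^{n+1},
\]
where $C_n$ is the constant giving equality for centered balls. It holds for star bodies \cite[Section 9.2]{Gar}, and hence for $L$ by approximating the pinched radial function. Substituting into (\ref{eq:W}) bounds $|K|^{n-1}|L|$ from above, and every step is an equality when $K$ is a ball. In polar coordinates, the bound is
\begin{equation}\label{eq:Petty}
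\Big(\frac{|K|}{\omega_n}\Big)^{n-1}\int_{\S^{n-1}}\Big(\frac{b_K}{\omega_{n-1}}\Big)^{-n}d\sigma\le1,
\end{equation}
which is (\ref{eq:main}) for $k=n-1$.

\section{Proof of the isoperimetric inequality}\label{sec:iso}

\subsection{The entropy inequality}

Let $1\le k\le n-2$, and let $\mu$ be an isotropic measure on $G_{n,k}$ with a pinched density. Let $N_F:F\to\R_+$ be even and $1$-homogeneous, with $(F,\theta)\mapsto N_F(\theta)$ pinched on $\{\theta\in\S(F)\}$. For $v\in\S^{n-1}$ define
\[
H(v):=\frac1c\int N_F(P_Fv)\,d\mu(F),\qquad f(v):=\int_{G_{v^\perp,k}}\frac{d\mu}{d\sigma}\,d\sigma .
\]
Thus $f$ is the density of $v$ when $F$ has law $\mu$ and $v$ is uniform on $\S(F^\perp)$. Put
\[
\EE:=k\int f\log H\,d\sigma+D(f)+\int\log\Big(\int_{\S(F)}N_F^{-k}\,d\sigma\Big)d\mu(F).
\]

\begin{prop}\label{prop:key}
We always have $\EE\ge-\frac1{10}$. There is a universal $k_0\ge2$ such that $\EE\ge0$ whenever $n>k_0$.
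\end{prop}

The proof is deferred to Section \ref{sec:ent}.

\subsection{Induction on the dimension}

For $\tau\ge1$ put
\[
\rho_K(F):=\frac{\omega_k}{|K_F|},\qquad I(K):=\Big(\int\rho_K^{n/\tau}d\sigma\Big)^\tau,\qquad M_{n,k}(\tau):=\sup_{|K|>0}\Big(\frac{|K|}{\omega_n}\Big)^kI(K).
\]
Then $\Q_{k,-n/\tau}(K)\ge M_{n,k}(\tau)^{-1/n}\Q_{k,-n/\tau}(B_K)$. Balls show that $M_{n,k}(\tau)\ge1$, and (\ref{eq:Petty}) says that $M_{k+1,k}(1)=1$.

\begin{prop}\label{prop:rec}
For $n\ge k+2$ we have $M_{n,k}(\tau)\le e^{1/10}M_{n-1,k}(\tau)$. If also $n>k_0$, then $M_{n,k}(\tau)\le M_{n-1,k}(\tau)$.
\end{prop}
\begin{proof}
Let $0<M<M_{n,k}(\tau)$, and put $\V:=\omega_n(M/I)^{1/k}$, with $\V=0$ on null sets. By Lemma \ref{lem:red}, some set $A$ is reduced for $\V$. Let $\mu$ be the probability measure proportional to $\rho_A^{n/\tau}\sigma$, and let $I_0:=I(A)$. Then
\begin{equation}\label{eq:I0}
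\log I_0\le n\int\log\rho_A\,d\mu-\tau D(\mu),
\end{equation}
for the moment with equality. By (\ref{eq:first}) and Lemma \ref{lem:ero},
\begin{equation}\label{eq:EL}
b_A(v)\ge\frac nk\,\omega_n\Big(\frac M{I_0}\Big)^{1/k}\int\frac{b_{A_F}(P_Fv)}{|A_F|}\,d\mu(F)\qquad\text{for all }v.
\end{equation}

Take $S$ from Lemma \ref{lem:pos}, and replace $(A,\mu)$ by $(S^{-*}A,S_*\mu)$, keeping the number $I_0$. By (\ref{eq:lin}), inequality (\ref{eq:EL}) is preserved. The right side of (\ref{eq:I0}) changes by $n(1-\tau)\int\log J_S\,d\mu\ge0$. So both inequalities hold with $\mu$ isotropic.

Set $N_F:=\omega_k\,b_{A_F}/(\omega_{k-1}|A_F|)$. By (\ref{eq:c}), inequality (\ref{eq:EL}) becomes
\begin{equation}\label{eq:low}
b_A(v)/\omega_{n-1}\ge(M/I_0)^{1/k}H(v),\qquad v\in\S^{n-1}.
\end{equation}
Inequality (\ref{eq:Petty}) inside $F$, which is trivial when $k=1$, becomes
\begin{equation}\label{eq:PF}
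\pi(F):=\rho_A(F)\int_{\S(F)}N_F^{-k}\,d\sigma\le1 .
\end{equation}
Let $\mu_v$ be the conditional law of $F$ given $v$, a measure on $G_{v^\perp,k}$. The definition of $M_{n-1,k}(\tau)$, applied to $A_{v^\perp}$, and (\ref{eq:Gibbs}) give
\[
\log M_{n-1,k}(\tau)\ge k\log\frac{b_A(v)}{\omega_{n-1}}+(n-1)\int\log\rho_A\,d\mu_v-\tau D(\mu_v).
\]
Integrate against $f\,d\sigma$, and use the chain rule $\int D(\mu_v)f\,d\sigma=D(\mu)-D(f)$ together with (\ref{eq:low}) and (\ref{eq:I0}). We obtain
\begin{align}
\log\frac{M_{n-1,k}(\tau)}M&\ge k\int f\log H\,d\sigma+\tau D(f)-\int\log\rho_A\,d\mu\nonumber\\
&\ge\EE-\int\log\pi\,d\mu\ \ge\ \EE.\label{eq:chain}
\end{align}
Now apply Proposition \ref{prop:key} and let $M\uparrow M_{n,k}(\tau)$.
\end{proof}

\subsection{Concluding the proof}

Starting from $M_{k+1,k}(1)=1$, Proposition \ref{prop:rec} gives
\[
\log M_{n,k}(1)\le\tfrac1{10}\big(\min(n,k_0)-k-1\big)_+ .
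\]
This proves the inequality in Theorem \ref{thm:main}, and Theorem \ref{thm:all}(i).

For Theorem \ref{thm:all}(ii), we first use Lutwak's bootstrap \cite{Lut88}, as in \cite[Section 7]{MY}. Put
\[
a_j:=\Big(\int_{G_{n,j}}(|K_G|/\omega_j)^{-(j+1)}d\sigma\Big)^{-\frac1{j(j+1)}}.
\]
Applying (\ref{eq:Petty}) inside each $G\in G_{n,j+1}$, and then Jensen's inequality, gives $a_j\ge a_{j+1}$. Hence $a_k\ge a_n$, which is the claim for $p=-(k+1)$. If $k<k_0<n$, this shows that $M_{k_0,k}(\tau)=1$ for $\tau=k_0/(k+1)$. Proposition \ref{prop:rec} then gives the claim for $p=-n(k+1)/k_0$. All remaining cases follow from these, from (\ref{eq:main}) for $k\ge k_0$, and from Jensen's inequality. \qed

\section{Proof of the entropy inequality}\label{sec:ent}

Multiplying all the $N_F$ by one constant does not change $\EE$. So we assume that the last term in $\EE$ is zero. Unmarked integrals in this section are over $(\S^{n-1},\sigma)$. Put
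\[
m(v):=\int|P_Fv|\,d\mu(F),\qquad H_0:=m/c,\qquad u:=1-H_0 .
\]
Thus $H_0$ is the function $H$ for the choice $N_F=|\cdot|$, and $\int u=0$. Since $\mu$ is isotropic and has a density, $\alpha<m\le\sqrt\alpha$. By (\ref{eq:eta}), $u\ge-C(1-\alpha)/k$.

\subsection{The universal bound}

Apply (\ref{eq:BL}) to $g_F=e^{-N_F}$. Polar coordinates give $n!\,\omega_n(\alpha/c)^n\int H^{-n}\le(k!\,\omega_k)^{1/\alpha}$, that is,
\begin{equation}\label{eq:crude}
\alpha\log\int H^{-n}\le\eta_k-\alpha\eta_n<\tfrac1{10}.
\end{equation}
The same holds for $H_0$. By (\ref{eq:Gibbs}) with $\varphi=-n\log H$,
\begin{equation}\label{eq:crude2}
\EE\ge(1-\alpha)D(f)-(\eta_k-\alpha\eta_n).
\end{equation}
This proves the first assertion of Proposition \ref{prop:key}.

\subsection{A bound with equality for Euclidean norms}

\begin{lemma}\label{lem:tight}
Define functions on the sphere by $B:=(H_0/H)^k$ and $q:=\min\big(\frac{m^2}{\alpha^2},\frac{n+1}{k+1}\big)>1$. Then
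\[
\int H_0\,\frac{B^q-1}q\le0 .
\]
\end{lemma}
\begin{proof}
Let $\Psi_j(\lambda):=\mathbb Ee^{\lambda\chi_j}$ and $\ell_j:=\Psi_j'/\Psi_j>0$. Then $\Psi_j'=r_j\Psi_{j+1}$. Integration by parts gives
\begin{equation}\label{eq:Ric}
\ell_j\ell_{j+1}=j+\lambda\ell_j,\qquad \ell_j'=j+\lambda\ell_j-\ell_j^2>0,
\end{equation}
the last quantity being a variance. Hence $\ell_j$ increases with $j$, and so does $j/\ell_j=\ell_{j+1}-\lambda$. It follows that $\ell_k'=\ell_k(\ell_{k+1}-\ell_k)\le\ell_k^2/k$. So the decreasing bijection $\Psi_k^{-1/k}:\R\to(0,\infty)$ is convex, and therefore so is its inverse $\Lambda$.

Apply (\ref{eq:BL}) to
\[
g_F(x)=(2\pi)^{-k/2}\exp\big(|x|\,\Lambda(N_F(x/|x|))-|x|^2/2\big),
\]
whose integral is $\int_{\S(F)}N_F^{-k}d\sigma$. By Jensen's inequality, $\int|P_Fv|\,\Lambda(N_F(P_Fv/|P_Fv|))\,d\mu\ge m\,\Lambda(H/H_0)$. By isotropy, the Gaussian factors combine to the standard Gaussian density on $\R^n$. With $\kappa:=m/\alpha$, we obtain
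\begin{equation}\label{eq:G}
\int G_\kappa(B)\le1,\qquad\text{where }G_\kappa(\Psi_k(\lambda)):=\Psi_n(\kappa\lambda).
\end{equation}

Fix $v$, and hence $\kappa$ and $q$. We claim that $L(\lambda):=\kappa\ell_{n+1}(\kappa\lambda)\ge q\,\ell_{k+1}(\lambda)$ on $\R$. Let $1<a<q$. As $\lambda\to-\infty$ we have $L\sim(n+1)/|\lambda|$ and $\ell_{k+1}\sim(k+1)/|\lambda|$, so $L>a\ell_{k+1}$ there. At any point where $L=a\ell_{k+1}$, (\ref{eq:Ric}) gives $n+1+\lambda L>0$ and
\[
L'=\kappa^2(n+1+\lambda L)-L^2>a\big(a(k+1)+\lambda L\big)-L^2=a^2\ell_{k+1}'>a\ell_{k+1}'.
\]
So there is no first such point, and the claim follows.

At $b=\Psi_k(\lambda)$ we have $\alpha G_\kappa'(b)=H_0\Psi_{n+1}(\kappa\lambda)/\Psi_{k+1}(\lambda)$. Therefore
\[
\frac{d\log G_\kappa'}{d\log b}=\frac{L-\ell_{k+1}}{\ell_k}\ge q-1 .
\]
Hence $\alpha G_\kappa'(b)\ge H_0b^{q-1}$ for $b\ge1$, and the reverse inequality holds for $b\le1$. Integrating from $1$ gives $\alpha(G_\kappa(b)-1)\ge H_0(b^q-1)/q$. Now use (\ref{eq:G}).
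\end{proof}

\subsection{A spectral estimate}

Write $d:=n-k$, and let $f_j$ be the component of $f$ in the spherical harmonics of degree $2j$. Isotropy of $\mu$ gives $f_1=0$.

\begin{lemma}\label{lem:spec}
Let $\vartheta:=\frac{d(d+2)}{k(k+2)(n+1)(n+3)}$. Then $\int fu\ge\vartheta^{-1}\int u^2$. If $k\ge2$, there is a spherical harmonic $Y$ of degree $4$ with $u\le\frac1k+\frac Y2$ and $\|Y\|_2\le16\|u\|_2$.
\end{lemma}
\begin{proof}
Under $\sigma$, the variable $t=|P_Fv|^2$ has the $\mathrm{Beta}(k/2,d/2)$ law. Average a harmonic $W$ of degree $2j$ over $O(F)\times O(F^\perp)$. The result is the Jacobi polynomial ${}_2F_1(-j,j+\frac n2-1;\frac k2;t)$ multiplied by $\int_{\S(F^\perp)}W\,d\sigma$. Integrating term by term against $t^a$ and using the Pfaff--Saalsch\"utz sum \cite[Section 2.2]{AAR}, we find
\[
\frac{\int t^aW}{\int t^a}=\gamma_j(a)\int_{\S(F^\perp)}W\,d\sigma,\qquad\gamma_j(a):=\frac{(-a)_j\,(d/2)_j}{(k/2)_j\,(n/2+a)_j},
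\]
where $(x)_j$ is the rising factorial. Integration against $\mu$ yields
\[
\int|P_Fv|^{2a}d\mu=\Big(\int t^a\Big)\sum_j\gamma_j(a)f_j(v).
\]

For $a=\frac12$ and $j\ge1$ the multipliers are negative and decrease in absolute value, and $|\gamma_2(\frac12)|=\vartheta$. So $u=\sum_{j\ge2}|\gamma_j(\frac12)|f_j$, which gives the first claim.

For $a=2$ we get $\int(t/\alpha-1)^2d\mu=(A-1)+Y$, where $A:=\alpha^{-2}\int t^2\le1+\frac2k$ and $Y:=A\gamma_2(2)f_2$. Since $\gamma_2(2)\le8\vartheta$, we have $\|Y\|_2\le16\|u\|_2$. Finally, $\sqrt z\ge1+\frac12(z-1)-\frac12(z-1)^2$ for $z\ge0$. Taking $z=t/\alpha$ gives $H_0\ge m/\sqrt\alpha\ge1-\frac1k-\frac Y2$.
\end{proof}

\subsection{Reduction to an estimate on $u$}

Let $0<\beta\le k$ with $k+\beta<n$. Put $q':=q/(q-1)$ and
\[
w:=H_0^{-k-1}e^{\beta u},\qquad\Omega:=H_0\frac{w^{q'}-1}{q'}-(k+1+\beta)u .
\]
Let $U$ be empty or of the form $\{u>u_0\}$ with $u_0>0$. We claim that $\EE\ge0$ as soon as
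\begin{equation}\label{eq:goal}
\int_{U^c}\Omega+2\sigma(U)^{1-\frac{k+\beta}n}\le\frac\beta\vartheta\int u^2 .
\end{equation}
Indeed, Young's inequality gives
\[
H^{-k}e^{\beta u}=H_0wB\le\Big[H_0\frac{B^q-1}q+H_0+(k+1+\beta)u\Big]+\Omega .
\]
The bracket is non-negative on $U$, and has integral at most $1$ by Lemma \ref{lem:tight}. On $U$ we use instead $e^{\beta u}\le H_0^{-\beta}$, H\"older's inequality, and (\ref{eq:crude}) for $H$ and $H_0$. These give $\int_UH^{-k}e^{\beta u}\le2\sigma(U)^{1-(k+\beta)/n}$. So (\ref{eq:goal}) and Lemma \ref{lem:spec} imply
\[
\int H^{-k}e^{\beta u}\le1+\beta\int fu\le\exp\Big(\beta\int fu\Big).
\]
Now (\ref{eq:Gibbs}), with $\varphi=-k\log H+\beta u$, gives $\EE\ge0$.

Suppose that the second assertion of Proposition \ref{prop:key} fails. Then $\EE<0$ along a sequence of data with $n\to\infty$. After passing to a subsequence, we are in one of the three cases below. In each we verify (\ref{eq:goal}) for large $n$, which is a contradiction. Constants $C$ are uniform along the sequence.

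\subsection{Case 1: $k$ is fixed}

Take $\beta=k$, so that $\beta/\vartheta\ge k^2(k+2)$. The function $g(z):=(1-z)^{-k}e^{kz}$ has increasing second derivative on $z<1$, and $\frac12g''(0)=2k^2+\frac k2$. So we can fix $u_0\in(0,1)$ with $\frac12g''(u_0)<k^2(k+2)$. Let $U=\{u>u_0\}$. Off $U$ we have $q'\to1$ uniformly, and hence
\[
\Omega=g(u)-1-2ku+o(1)u^2\le\big(\tfrac12g''(u_0)+o(1)\big)u^2 .
\]

It remains to show that $\sigma(U)^{1-2k/n}=o(\int u^2)$ when $U\ne\emptyset$. As $H_0$ is the restriction of a norm and $H_0\le C$, the function $u$ is $C$-Lipschitz. Put $a:=\sigma(u>u_0/2)$. This set contains a cap of fixed radius. With the inequalities of Chebyshev and Poincar\'e, this gives
\[
e^{-Cn}\le a\le C\int u^2\le C/n .
\]
The function $\psi:=(u-u_0/2)_+$ vanishes outside a set of measure $a\le\frac12$. So $\int\psi^2\le2\,\mathrm{Var}\,\psi\le Ca/n$, and $\sigma(U)\le Ca/n$. Therefore $\sigma(U)^{1-2k/n}\le Cn^{-1/2}a=o(\int u^2)$.

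\subsection{Case 2: $k\to\infty$ and $\alpha\le1-2\delta$ for a fixed $\delta>0$}

Take $\beta=\sqrt k$ and $U=\{u>2/k\}$. Off $U$ we have $|u|\le C/k$ and $q=(1+O(1/k))/\alpha$. So $q'\le C$, and $\Omega\le Ck^2u^2$ by Taylor's formula.

Harmonics of degree $4$ satisfy $\|Y\|_r\le(r-1)^2\|Y\|_2$ for $r\ge2$, in every dimension \cite{Duo}. (This also follows from Gaussian hypercontractivity.) Take $r=2/\delta$. By Lemma \ref{lem:spec} and Markov's inequality, for large $n$,
\[
\sigma(U)^{1-\frac{k+\beta}n}\le\sigma(Y>2/k)^\delta\le k^2\|Y\|_r^2\le Ck^2\int u^2 .
\]
Since $\beta/\vartheta\ge k^{5/2}$, (\ref{eq:goal}) follows.

\subsection{Case 3: $\eps:=1-\alpha\to0$}

Take $\beta=1$ and $U=\emptyset$. Since $d\ge2$, we have $1/\vartheta\ge k^2/(2\eps^2)$. It is therefore enough to prove
\begin{equation}\label{eq:goal3}
\int\Omega\le\frac{Ck^2}\eps\int u^2 .
\end{equation}
By (\ref{eq:eta}), $c-\alpha=(\frac12+o(1))\eps$. Define $y<1$ by $m-\alpha=(1-y)(c-\alpha)$. Then $u=(1-\alpha/c)y=(\frac12+o(1))\eps y$, and $y\ge-C/k$.

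\medskip\noindent\textbf{A pointwise bound.}
We show that $y\le\frac35$ everywhere for large $n$. By (\ref{eq:eta}), $\eta_k-\alpha\eta_n\le\eps\eta+O(k^{-2})\le\eps/10$. So $\EE<0$ and (\ref{eq:crude2}) force $D(f)\le\frac1{10}$.

Suppose that $y(e)>\frac35$, and write $x=|P_Fe|$ and $s=1-x^2$. Then
\[
\int s\,d\mu=\eps,\qquad\int\frac{sx}{1+x}\,d\mu=m(e)-\alpha\le\big(\tfrac15+o(1)\big)\eps .
\]
Hence $\mu(s>\sqrt\eps)\le\sqrt\eps$ and $\int_{\{s\le\sqrt\eps\}}s\,d\mu\le(\frac25+o(1))\eps$. The mean of $n\scalar{v,e}^2$ over $\S(F^\perp)$ is $s/\eps$. So $\xi:=\min(n\scalar{v,e}^2,\eps^{-1/4})$ satisfies $\int f\xi\le\frac25+o(1)$. Under $\sigma$, $\xi$ converges in law to $\chi_1^2$, so $\int e^{-3\xi/4}\to(5/2)^{-1/2}$. Now (\ref{eq:Gibbs}) gives $D(f)\ge\frac12\log\frac52-\frac3{10}-o(1)>0.15$, a contradiction.

\medskip\noindent\textbf{The size of $\Omega$.}
Put $X:=-k\log(1-y)$. For $0\le y\le\frac35$, convexity gives $ky\le X\le2ky$ and $\frac{ky}{2(1-y)}\le0.82X$. We also have
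\[
q'\le\frac{1+o(1)}{\eps(1-y_+)},\qquad\log w=(k+2)u+O(ku^2)=\big(\tfrac12+o(1)\big)k\eps y .
\]
So $q'(\log w)_+\le0.83X_+$. Since $e^z-1\le z+\frac12z^2e^{z_+}$, we obtain
\begin{equation}\label{eq:Om}
\Omega\le\frac{Ck^2}\eps\,u^2e^{0.83X_+}.
\end{equation}

\medskip\noindent\textbf{The tail of $X$.}
Let $V:=\alpha-m^2$, and now write $x=|P_Fv|$. For a unit vector $e\perp v$, isotropy gives $\partial_em=\int\scalar{P_Fv,e}(\frac1x-\frac m\alpha)\,d\mu$. Since $|\scalar{P_Fv,e}|\le x\sqrt{1-x^2}$, the Cauchy--Schwarz inequality bounds the spherical gradient:
\begin{equation}\label{eq:grad}
|\nabla m|^2\le\int(1-x^2)\,d\mu\int\Big(1-\frac{mx}\alpha\Big)^2d\mu=\frac{\eps V}\alpha .
\end{equation}
The spherical Laplacian is $\Delta m=(k-1)\int x^{-1}d\mu-(n-1)m$, in the weak sense. Again by Cauchy--Schwarz, $(1-m)^2\le(m-\alpha)\int\frac{1-x}x\,d\mu$. Substituting and simplifying,
\begin{equation}\label{eq:lap}
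\Delta m\ge\frac{\eps\,\big(nV-(1-m)\big)}{m-\alpha}.
\end{equation}

Consider the set $T:=\{X>80\}$, on which $ky\ge40$. We have $V=(\alpha-c^2)+(c+m)(c-\alpha)y$, with $0\le\alpha-c^2\le C\eps/k$. So on $T$, $\eps y/2\le V\le C\eps y$ and $nV\ge20\eps\ge20(1-m)$. Put $W:=n\eps V/(m-\alpha)$. On $T$, (\ref{eq:grad}) and (\ref{eq:lap}) give
\[
\Delta m\ge0.95\,W,\qquad-\scalar{\nabla X,\nabla m}=\frac{k|\nabla m|^2}{m-\alpha}\le W,\qquad\frac{\eps X}C\le W\le C\eps X.
\]
Integrate by parts against the Lipschitz function $\psi:=(e^{0.85(X-80)}-1)_+$:
\[
0.95\int_T\psi W\le\int\psi\,\Delta m\le0.85\int_T(\psi+1)W .
\]
It follows that $\int_TXe^{0.85X}\le C\int_TX\le Ck^2\int y^2$. On $T$ we have $k^2y^2e^{0.83X}\le CXe^{0.85X}$. Hence $\int y^2e^{0.83X_+}\le C\int y^2$. As $u$ is a constant multiple of $y$, (\ref{eq:Om}) gives (\ref{eq:goal3}). This completes the proof of Proposition \ref{prop:key}. \qed

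\section{Analysis of equality}\label{sec:eq}

Ellipsoids give equality in (\ref{eq:main}) by affine invariance. For the converse, by Theorem \ref{thm:MY}, it is enough to show that equality forces $K$ to be convex.

Let $\hat K$ be the convex hull of the support of $1_K\,dx$, so that $K\subset\hat K$ up to a null set. If $K_F$ agrees up to a null set with a closed convex set, then that set contains $P_F\hat K$. Thus
\begin{equation}\label{eq:hull}
K_F\text{ convex}\quad\Longrightarrow\quad|K_F|=|P_F\hat K| .
\end{equation}

\begin{prop}\label{prop:eq}
Let $n\ge2$, and let $\nu$ have a pinched density on $\S^{n-1}$. If equality holds in (\ref{eq:W}), then $K$ is convex.
\end{prop}

Normalize so that $|K|=|Z|=1$, where $Z=Z_\nu$. Applying (\ref{eq:W}) to $\nu+\eps\delta_v$ and letting $\eps\downarrow0$ gives $b_K\ge b_Z$. Both functions have $\nu$-integral $n$, so $b_K=b_Z$ almost everywhere. It suffices to show that $K_{v^\perp}$ is convex for almost every $v$. Indeed, (\ref{eq:hull}) and (\ref{eq:W}) for $\hat K$ then give $|\hat K|\le|K|$.

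\subsection{Step 1: the plane}

For $\theta\in\S^1$, identify $K_{\R\theta}$ with a set $A_\theta\subset\R$, and let $h$ be the support function of $Z$. Call $\theta$ \emph{good} if $|A_\theta|=2h(\theta)$. Almost every $\theta$ is good. For good $\theta$ put $\phi_\theta(s):=|A_\theta\cap(-\infty,s]|-h(\theta)$. Fix three good directions $\theta_1,\theta_2,\theta_3$, no two of them parallel.

By homogeneity we may replace $\nu$ by a probability measure on a concentric circle. Any $z\in Z$ can be written as $z=-\frac12\int\varsigma(v)v\,d\nu$ with $|\varsigma|\le1$. Draw $v$ from $\nu$, and multiply it by a random sign of conditional mean $\varsigma(v)$. Let $v_1,v_2,\dots$ be independent copies of the result. Almost surely, the directions perpendicular to the $v_i$ are good, and
\[
\frac1N\sum_{i\le j}\scalar{v_i,\theta}_\pm=\frac jN\big(h(\theta)\mp\scalar{z,\theta}\big)+o(1)
\]
as $N\to\infty$, uniformly in $j\le N$ and $\theta$.

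Put $K^0:=K$ and $K^j:=E_{v_j/N}K^{j-1}$. By Lemma \ref{lem:ero}, for good $\theta$ and almost every $x\in K^j$,
\[
\Big|\phi_\theta(\scalar{x,\theta})-\frac jN\scalar{z,\theta}\Big|\le\Big(1-\frac jN\Big)h(\theta)+o(1).
\]
In particular, $b_{K^j}(v_{j+1})\le(1-j/N)\,b_Z(v_{j+1})+o(1)$. Sum the volume losses and use the law of large numbers with $\int b_Z\,d\nu=2$. This gives $|K^{\lfloor tN\rfloor}|\ge(1-t)^2-o(1)$ for each $t<1$. Letting $N\to\infty$ and then $t\to1$, we find by compactness a point $x(z)$ with
\[
\phi_{\theta_i}(\scalar{x(z),\theta_i})=\scalar{z,\theta_i},\qquad i=1,2,3.
\]

Let $\psi_i$ be a monotone right inverse of $\phi_{\theta_i}$. For $z$ outside countably many lines, $\scalar{x(z),\theta_i}=\psi_i(\scalar{z,\theta_i})$. Choose non-zero $c_i$ with $\sum c_i\theta_i=0$. Then $\sum c_i\psi_i(\scalar{z,\theta_i})=0$ for almost every $z\in Z$. Differentiate in the sense of distributions along $\theta_2^\perp$ and then along $\theta_3^\perp$. This gives $\psi_1''=0$ on $(-h(\theta_1),h(\theta_1))$. So $\psi_1$ is affine, and $A_{\theta_1}$ is an interval up to a null set, as required.

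\subsection{Step 2: higher dimensions}

Let $n\ge3$. By Theorem \ref{thm:W}, $K$ is reduced for $\V_\nu$. By Lemma \ref{lem:Wstep}, for almost every $v$ the set $K_{v^\perp}$ gives equality in (\ref{eq:W}) with $(P_{v^\perp})_*\nu$. Transferred to $\S(v^\perp)$ by homogeneity, this measure again has a pinched density. So $K_{v^\perp}$ is convex by induction, and Proposition \ref{prop:eq} is proved.

\subsection{Step 3: concluding the proof of Theorem \ref{thm:main}}

If $k=n-1$, equality in (\ref{eq:Petty}) forces equality in (\ref{eq:W}) for the measure of Subsection \ref{sub:Petty}. Transferred to the sphere, that measure has density proportional to $b_K^{-n-1}$, which is pinched. So $K$ is convex.

Now let $k_0\le k\le n-2$, and assume equality in (\ref{eq:main}). Since (\ref{eq:main}) holds for all subsets of $K$, the set $K$ is reduced for the functional $\V$ in the proof of Proposition \ref{prop:rec}, with $\tau=M=1$. Run that proof with $A=K$. The left side of (\ref{eq:chain}) is zero and $\EE\ge0$, so $\pi=1$ almost everywhere. Thus almost every $K_F$ gives equality in (\ref{eq:Petty}), and is convex by the previous paragraph. By (\ref{eq:hull}), $\Phi_k(\hat K)=\Phi_k(K)$. Then (\ref{eq:main}) for $\hat K$ gives $|\hat K|\le|K|$, so $K$ is convex. \qed

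\section{Concluding remarks}\label{sec:end}

Theorem \ref{thm:MY} was used only to identify the convex equality cases. For $k\ge k_0$, the argument is therefore also a new proof of the inequality for convex bodies. It starts from Petty's inequality, a route asked about in \cite[Section 8.2]{MY}.

What remains of Gardner's question concerns finitely many pairs $(n,k)$. By Proposition \ref{prop:rec}, if (\ref{eq:main}) holds for Borel sets in $\R^{k_0}$ for a given $k<k_0$, then it holds for that $k$ in all higher dimensions. It would suffice to prove $\EE\ge0$ for $n\le k_0$, which we have not done.

\begin{thebibliography}{99}\small
\bibitem{AAR} G.~E. Andrews, R.~Askey and R.~Roy. \emph{Special functions}. Cambridge University Press, 1999.
\bibitem{Ball} K.~Ball. Shadows of convex bodies. \emph{Trans. Amer. Math. Soc.}, 327:891--901, 1991.
\bibitem{Barthe} F.~Barthe. On a reverse form of the Brascamp--Lieb inequality. \emph{Invent. Math.}, 134:335--361, 1998.
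\bibitem{BB} H.~Br\'ezis and F.~E. Browder. A general principle on ordered sets in nonlinear functional analysis. \emph{Adv. Math.}, 21:355--364, 1976.
\bibitem{Bus} H.~Busemann. Volume in terms of concurrent cross-sections. \emph{Pacific J. Math.}, 3:1--12, 1953.
\bibitem{CCE} E.~A. Carlen and D.~Cordero-Erausquin. Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities. \emph{Geom. Funct. Anal.}, 19:373--405, 2009.
\bibitem{Duo} J.~Duoandikoetxea. Reverse H\"older inequalities for spherical harmonics. \emph{Proc. Amer. Math. Soc.}, 101:487--491, 1987.
\bibitem{Gar} R.~J. Gardner. \emph{Geometric tomography}. Cambridge University Press, second edition, 2006.
\bibitem{Gri} E.~L. Grinberg. Isoperimetric inequalities and identities for $k$-dimensional cross-sections of convex bodies. \emph{Math. Ann.}, 291:75--86, 1991.
\bibitem{Had} H.~Hadwiger. \emph{Vorlesungen \"uber Inhalt, Oberfl\"ache und Isoperimetrie}. Springer, 1957.
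\bibitem{KPP} R.~Karasev, A.~Petrunin and A.~Plakhov. An isoperimetric inequality for mean shadow. arXiv:2606.10608, 2026.
\bibitem{Lin} Y.~Lin. The Petty projection inequality for sets of finite perimeter. arXiv:2102.07103, 2021.
\bibitem{Lut84} E.~Lutwak. A general isepiphanic inequality. \emph{Proc. Amer. Math. Soc.}, 90:415--421, 1984.
\bibitem{Lut88} E.~Lutwak. Inequalities for Hadwiger's harmonic Quermassintegrals. \emph{Math. Ann.}, 280:165--175, 1988.
\bibitem{MY} E.~Milman and A.~Yehudayoff. Sharp isoperimetric inequalities for affine quermassintegrals. \emph{J. Amer. Math. Soc.}, 36:1061--1101, 2023. arXiv:2005.04769.
\bibitem{Petty} C.~M. Petty. Isoperimetric problems. In \emph{Proc. Conf. Convexity and Combinatorial Geometry (Norman, Okla.)}, pages 26--41, 1971.
\bibitem{Sch} R.~Schneider. \emph{Convex bodies: the Brunn--Minkowski theory}. Cambridge University Press, second edition, 2014.
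\bibitem{Tyler} D.~E. Tyler. A distribution-free $M$-estimator of multivariate scatter. \emph{Ann. Statist.}, 15:234--251, 1987.
\bibitem{Wang} T.~Wang. The affine Sobolev--Zhang inequality on $BV(\R^n)$. \emph{Adv. Math.}, 230:2457--2473, 2012.
\bibitem{Zhang} G.~Zhang. The affine Sobolev inequality. \emph{J. Differential Geom.}, 53:183--202, 1999.
\end{thebibliography}

\end{document}
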